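\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\ath}{\operatorname{artanh}}
\newcommand{\LL}{\mathcal L}
\newcommand{\XX}{\mathcal X}
\newcommand{\K}{\mathfrak K}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\Q}{\mathfrak Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\N}{\mathrm N}
\newcommand{\PP}{\overline\Pi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Almost Every Quadratic Field Is Determined\\ by Its Fundamental Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
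\maketitle

\begin{abstract}
We prove an everywhere unramified Neukirch--Uchida theorem for almost all quadratic fields. Outside a set of discriminants of density zero, a quadratic field is determined among all quadratic fields by the \'etale fundamental group of its ring of integers, and even by the maximal three-step solvable quotient of that group. It follows that the kei coloring invariants of Davis and Schlank distinguish almost every squarefree integer from all others. The proof is unconditional.
\end{abstract}

\tableofcontents

\section{Introduction}

Under Mazur's analogy, $\Spec\ZZ$ behaves like the three-sphere and a squarefree integer like a link in it. The ring of integers of a quadratic field then plays the part of a double cover branched along a link. In topology, such objects are largely determined by algebra. A closed hyperbolic three-manifold is determined by its fundamental group, by Mostow rigidity, and a knot is determined up to symmetry by its fundamental quandle \cite{Joy,Mat}.

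The closest arithmetic statement is the theorem of Neukirch and Uchida \cite{Neu,Uch}, by which a number field is determined by its absolute Galois group. That group belongs to the generic point. The counterpart of the group of a closed manifold is a much smaller one, in which no prime may ramify.

\begin{definition}
For a fundamental discriminant $d$, let $K_d=\QQ(\sqrt d)$, and let $K_d^{un}$ be its maximal extension unramified at all finite places. Put
$$\Pi_d=\Gal(K_d^{un}/K_d)=\pi_1^{\text{\'et}}(\Spec\mathcal O_{K_d}).$$
We write $\PP_d$ for the quotient of $\Pi_d$ by its third closed derived subgroup.
\end{definition}

These groups cannot determine every field, since $\Pi_d$ is trivial for $d=-3$, $-4$ and $-7$, among others \cite{Yam}. Their abelianizations fall far short: the narrow class groups with $|d|\le X$ have order at most $X^{1/2+o(1)}$, and so lie in at most $X^{1/2+o(1)}$ isomorphism classes. Our first goal is to show that two more steps of the derived series almost always suffice.

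\begin{theorem}\label{A}
All but $o(X)$ fundamental discriminants $d$ with $|d|\le X$ have the following property. If $d'$ is any fundamental discriminant and $\PP_d\simeq\PP_{d'}$ as profinite groups, then $d'=d$. In particular, $\Pi_d\simeq\Pi_{d'}$ implies $d'=d$.
\end{theorem}

There is no restriction on the sign or size of $d'$, and the isomorphism need not respect any further structure.

Our second goal concerns the invariants of Davis and Schlank \cite{DS}. A \emph{kei} is a set with an operation ${}^xy$ such that ${}^xx=x$ and each map $y\mapsto{}^xy$ is an automorphism of order at most two.

\begin{definition}[\cite{DS}]
For squarefree $n>1$, let $d(n)$ be the discriminant of $\QQ(\sqrt{n^*})$. Here $n^*=\prod_{p\mid n}p^*$, with $2^*=2$ and $p^*=(-1)^{(p-1)/2}p$ for odd $p$. The \emph{fundamental kei} $\K_n$ is the profinite set of primes of $K_{d(n)}^{un}$ dividing $n$, with ${}^\p\q=\m_\p(\q)$. The \emph{meridian} $\m_\p$ is the nontrivial element of the inertia group of $\p$ over $\QQ$. For a finite kei $\mathcal K$, we write $\col_{\mathcal K}(n)$ for the number of continuous morphisms $\K_n\to\mathcal K$.
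\end{definition}

Davis and Schlank show that these numbers are finite and study their averages. We show that together they are almost always a complete invariant.

\begin{theorem}\label{B}
All but $o(X)$ squarefree integers $1<n\le X$ have the following property. If $m>1$ is squarefree and $\col_{\mathcal K}(m)=\col_{\mathcal K}(n)$ for every finite kei $\mathcal K$, then $m=n$. In particular, $\K_m\simeq\K_n$ implies $m=n$.
\end{theorem}

The idea of the proof is as follows. The group $\Pi_d$ knows the class numbers of the unramified extensions of $K_d$. For a CM extension of a totally real field, the relative class number is essentially a value $L(1,\xi)$, with no regulator. As $\xi$ runs over a coset of a group of quadratic characters, the Fourier transform of $\log L(1,\xi)$ is a sum of point masses of size about $1/\N\q$, placed at the Frobenius classes of the primes $\q$.

We show that a typical $d$ supplies enough characters to separate all primes up to a large power of $\log|d|$. One can then read off the norms of these primes, and the large sieve recovers $d$. For $d<0$, class numbers of real fields enter as an unknown term. That term depends only on a small part of the discriminants, and we remove it by taking differences.

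We do not compare $K_d$ with fields of higher degree. Nor do we show that every automorphism of $\Pi_d$ comes from a field automorphism.

\subsection{Structure of the Paper}
Section~\ref{S2} contains the algebra, including the recovery of $\Pi_{d(n)}$ from $\K_n$. Section~\ref{S3} collects analytic estimates. Section~\ref{S4} separates the small primes, and Section~\ref{S5} reads them from $L$-values. Sections~\ref{S6} and~\ref{S7} compare two typical fields in the real and imaginary cases. Section~\ref{S8} allows the second field to be arbitrary and proves the two theorems.

\subsection{Relation to Other Works}
The Neukirch--Uchida theorem has been extended to three-step solvable quotients by Sa\"idi and Tamagawa \cite{ST}, to restricted ramification by Ivanov \cite{Iv2} and Shimizu \cite{Shi}, and to tame ramification by Karshon and Shusterman \cite{KS}. These theorems allow infinitely many primes to ramify, and their proofs go through decomposition groups. Ivanov \cite{Iv1} studies what can be recovered with finitely many ramified primes. We know of no earlier result of this kind for everywhere unramified groups.

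Over finite fields, hyperbolic curves are determined by their fundamental groups, by work of Tamagawa \cite{Tam} and Mochizuki \cite{Moc}. Detecting points through the arithmetic of covers is an idea of Tamagawa. Reconstruction from $L$-functions appears in \cite{CSLMS} and, for unramified covers of curves, in \cite{BV}; here we have only one real number for each character. The influence of small primes on class numbers in towers is familiar from Tsfasman and Vl\u adu\c t \cite{TV}. Our use of the large sieve follows Linnik. The lifting argument in Lemma~\ref{lift} is Tate's, and the relations behind Lemma~\ref{cup} go back to Fr\"ohlich and Koch \cite{Koc}.

\section{Fundamental Groups and Fundamental Keis}\label{S2}

From now on, \emph{discriminant} means the discriminant of a quadratic field, and \emph{unramified} refers to finite places. A \emph{factorization} $d=d_1d_2$ divides the prime discriminants of $d$ into two sets, and $d_1,d_2$ are called \emph{factors}. We write $\omega(d)$ for the number of prime divisors of $d$, and $\chi_d$ for the character of $K_d$.

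For a number field $E$, we write $\Delta_E$ for its absolute discriminant and $h(E)$, $h^+(E)$ for its wide and narrow class numbers. Characters of $E$ are characters of its absolute Galois group with values $\pm1$, and $E_\psi$ is the field cut out by $\psi$. The group of unramified characters is $\XX(E)$. A character of a totally real field is \emph{even} (resp.\ \emph{odd}) if it is $1$ (resp.\ $-1$) on every complex conjugation.

\subsection{Class Numbers}
By genus theory, $\XX(K_d)$ has order $2^{\omega(d)-1}$ and consists of the restrictions of the $\chi_{d_1}$, for factors $d_1$ of $d$. These characters cut out the \emph{genus field} of $K_d$.

\begin{lemma}\label{transport}
An isomorphism $\sigma\colon\PP_d\to\PP_{d'}$ induces a bijection $E\mapsto E^\sigma$ between the unramified abelian extensions of $K_d$ and of $K_{d'}$, preserving degrees and inclusions. It also induces isomorphisms $\XX(E)\to\XX(E^\sigma)$, $\psi\mapsto\psi^\sigma$, compatible with restriction, such that
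$$h^+(E_\psi)=h^+\big((E^\sigma)_{\psi^\sigma}\big).$$
In particular, $\omega(d)=\omega(d')$.
\end{lemma}
\begin{proof}
The subgroup of $\Pi_d$ fixing $E_\psi$ contains the second derived subgroup. Its abelianization, the narrow class group of $E_\psi$, can therefore be computed in $\PP_d$.
\end{proof}

We recall three classical formulas; see \cite[Ch.~4]{Was} and \cite{Lem}. If $E$ is totally real of degree $n$ and $\xi$ is odd, then
\begin{equation}\label{CM}
\frac{h(E_\xi)}{h(E)}=\frac{Qw}{(2\pi)^n}\sqrt{\frac{\Delta_{E_\xi}}{\Delta_E}}\;L_E(1,\xi),
\end{equation}
and the left side is an integer. Here $w$ counts the roots of unity in $E_\xi$, and $Q\in\{1,2\}$ is the unit index. We have $Qw=2$ unless $E_\xi$ is generated over $E$ by a root of unity or by the square root of a unit. For given $E$, this excludes only $O_n(1)$ characters.

For a discriminant $e$, let $R_e$ be the regulator of $K_e$. Thus $R_e=1$ for $e<0$ and $R_e\gg\log e$ for $e>0$. The formulas of Dirichlet and Kuroda give, for $d=d_1d_2$ with $d_1,d_2\ne1$,
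\begin{equation}\label{Kur}
h^+(K_d)\asymp\frac{\sqrt{|d|}\,L(1,\chi_d)}{R_d},\qquad
\frac{h^+(K_d(\sqrt{d_1}))}{h^+(K_d)}\asymp\frac{\sqrt{|d|}\,L(1,\chi_{d_1})L(1,\chi_{d_2})}{R_{d_1}R_{d_2}}.
\end{equation}

\subsection{Recovering the Group from the Kei}
Put $G_d=\Gal(K_d^{un}/\QQ)$. For each $p\mid d$, fix a prime above $p$. The map from the local Galois group to $G_d$ factors through
$$D_p=\Gal(\QQ_p^{un}(\sqrt d)/\QQ_p)\simeq\ZZ/2\times\widehat\ZZ,$$
where the first factor is inertia.

\begin{lemma}\label{lift}
Let $Z$ be a central subgroup of a finite group $H$, and let $\bar\rho\colon G_d\to H/Z$ be a continuous homomorphism. Suppose that a lift $\rho_p\colon D_p\to H$ is given for each $p\mid d$. Then $\bar\rho$ has a lift $G_d\to H$ that agrees with each $\rho_p$ on inertia.
\end{lemma}
\begin{proof}
For $p\nmid d$, choose an unramified local lift $\rho_p$. The obstruction in $H^2(\QQ,Z)$ to a global lift then vanishes at every finite prime.

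To see that it is zero, we may take $Z=\ZZ/m$. By Tate's theorem $H^2(\QQ,\QQ/\ZZ)=0$ \cite[\S6]{Ser}, the obstruction is the boundary of a $\QQ/\ZZ$-valued Dirichlet character. The restriction of this character to each $\ZZ_p^\times$ is divisible by $m$. Hence so is the character, and its boundary vanishes.

We thus have a lift $\rho$ on $\Gal(\overline\QQ/\QQ)$. On inertia at $p$ it differs from $\rho_p$ by a homomorphism $\ZZ_p^\times\to Z$, which is trivial for almost all $p$. Twisting by a $Z$-valued Dirichlet character removes these differences. The resulting lift is unramified over $K_d$, so it factors through $G_d$.
\end{proof}

We use three facts from \cite[\S\S2.2, 3.2]{DS}. The meridians generate $G_{d(n)}$ topologically. The numbers $\col_{\mathcal K}(n)$ are finite. Finally, if $f\colon\K_n\to\mathcal K$ is onto a finite kei, then $G_{d(n)}$ acts continuously on $\mathcal K$ so that $f$ is equivariant.

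\begin{proposition}\label{Wirt}
Let $H$ be a finite group, and regard $I(H)=\{h:h^2=1\}$ as a kei under conjugation. Composition with $\p\mapsto\m_\p$ is a bijection from continuous homomorphisms $G_{d(n)}\to H$ to continuous kei morphisms $\K_n\to I(H)$.
\end{proposition}
\begin{proof}
The map is injective because the meridians generate. Given $f\colon\K_n\to I(H)$, we may assume that its image generates $H$. Let $Z$ be the center of $H$. The action of $G_{d(n)}$ on the image of $f$ gives $\bar\rho\colon G_{d(n)}\to H/Z$ with
$$\bar\rho(\m_\p)=f(\p)Z,\qquad f(g\p)=\bar\rho(g)f(\p)\bar\rho(g)^{-1}.$$
Let $\p$ be the chosen prime above $p\mid n$. As $D_p$ fixes $\p$, every lift of an element of $\bar\rho(D_p)$ commutes with $f(\p)$. So we may define $\rho_p$ by sending the inertia generator to $f(\p)$ and lifting a generator of $\widehat\ZZ$ arbitrarily. Lemma~\ref{lift} gives $\rho$ with $\rho(\m_\p)=f(\p)$ at the chosen primes. By conjugation this holds at all primes.
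\end{proof}

\begin{proposition}\label{coltopi}
If $\col_{\mathcal K}(m)=\col_{\mathcal K}(n)$ for all finite keis $\mathcal K$, then $\K_m\simeq\K_n$ and $\Pi_{d(m)}\simeq\Pi_{d(n)}$.
\end{proposition}
\begin{proof}
We follow Lov\'asz's counting argument \cite{Lov}. By induction on $|\mathcal K|$, the two keis have equally many surjections onto $\mathcal K$. They therefore have the same finite quotients.

Let $A_j$ be the image of $\K_n$ under the product of all its morphisms to keis of order at most $j$. This is a finite kei. Define $A_j'$ in the same way from $\K_m$. Then $A_j$ is a quotient of $\K_m$ that embeds in a product of keis of order at most $j$, so it is a quotient of $A_j'$. By symmetry, $A_j\simeq A_j'$. An isomorphism at level $j+1$ induces one at level $j$, and compactness gives $\K_m\simeq\K_n$.

By Proposition~\ref{Wirt}, there is an isomorphism $G_{d(m)}\simeq G_{d(n)}$ preserving meridians. In each group, $\Pi$ is the kernel of the character sending every meridian to $-1$.
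\end{proof}

\subsection{Cup Products}
Let $c(d)$ be the dimension of the subspace of $H^2(\Pi_d,\FF_2)$ spanned by cup products of degree one classes. A sum of such products vanishes exactly when the map from $\Pi_d$ to its maximal elementary abelian $2$-quotient lifts to the corresponding central extension. Hence $c(d)$ depends only on $\PP_d$.

\begin{lemma}\label{cup}
\begin{enumerate}
\item If all prime discriminants of $d$ are positive, then $c(d)<\omega(d)$.
\item Suppose that every prime $p\mid d$ is inert in $\QQ(\sqrt{-\ell})$ for at least two primes $\ell\mid d$ with $\ell\equiv3\pmod 4$. Then $c(d)=\omega(d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use coefficients $\FF_2$. The space $V=H^1(G_d)$ has a basis $(x_p)_{p\mid d}$ given by the prime discriminants, and it surjects onto $H^1(\Pi_d)$. The subgroup $\Pi_d$ is the kernel of $x=\sum x_p$, so restriction $H^2(G_d)\to H^2(\Pi_d)$ has kernel $x\cup V$. By Lemma~\ref{lift}, $H^2(G_d)$ embeds in $\bigoplus_pH^2(D_p)$.

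Let $a_p=x_p|_{D_p}$, and let $b_p$ be the nonzero unramified class. Then $b_p^2=0$, and $H^2(D_p)$ has basis $a_p^2$ and $\epsilon_p=a_pb_p$. For $\ell\ne p$ we have $x_\ell|_{D_p}=A_{p\ell}b_p$, where $A_{p\ell}=1$ exactly when $p$ is inert in the field of $x_\ell$. Under the embedding,
$$x_p^2\mapsto a_p^2,\qquad x_px_\ell\mapsto A_{p\ell}\epsilon_p+A_{\ell p}\epsilon_\ell\quad(p\neq\ell).$$
So the span of all products is the direct sum of $x\cup V$ and the span $U$ of the vectors $A_{p\ell}\epsilon_p+A_{\ell p}\epsilon_\ell$. Thus $c(d)=\dim U$.

In case (1), $A$ is symmetric by quadratic reciprocity, and $U$ lies in a hyperplane. In case (2), any two primes $\ell,\ell'\equiv3\pmod4$ dividing $d$ have $A_{\ell\ell'}\ne A_{\ell'\ell}$. Hence $\epsilon_\ell\in U$ for all such $\ell$ with at most one exception. Each $p\mid d$ then has some $\ell$ with $A_{p\ell}=1$ and $\epsilon_\ell\in U$, and so $\epsilon_p\in U$.
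\end{proof}

\section{Preliminary Analytic Estimates}\label{S3}

Throughout, $X$ is large and
$$\LL=\log X,\qquad Y=\LL^{20},\qquad Y_1=Y^{10},\qquad Y_2=\exp(\LL^{1/4}),\qquad s_0=1+e^{-\LL^2}.$$
Besides the theorems of Siegel and Siegel--Walfisz and the large sieve \cite[Ch.~5, 7]{IK}, we use the following results.

\medskip\noindent\textbf{Effective Chebotarev} \cite[Thm.~1.3]{LO}, \cite[Lemma~3]{Sta}. Let $\widetilde E/E$ be Galois with group $G$, let $n=[\widetilde E:\QQ]>1$, and let $\Delta=\Delta_{\widetilde E}$. Counting multiplicity, $\zeta_{\widetilde E}$ has at most one zero $\beta$ in $[1-1/(4\log\Delta),1)$. For a conjugacy class $C$ and $\log x\ge10n\log^2\Delta$,
\begin{equation}\label{Cheb}
\Big|\pi_C(x)-\tfrac{|C|}{|G|}\mathrm{Li}(x)\Big|\le\tfrac{|C|}{|G|}\mathrm{Li}(x^\beta)+O\big(xe^{-c\sqrt{(\log x)/n}}\big).
\end{equation}
The term with $\beta$ is omitted if there is no such zero.

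\medskip\noindent\textbf{Shiu's bound} \cite{Shiu}. If $f$ is multiplicative, $0\le f\le1$, $(a,r)=1$ and $r\le\sqrt x$, then
\begin{equation}\label{Shiu}
\sum_{\substack{n\le x\\ n\equiv a\ (r)}}f(n)\ll\frac{x}{\varphi(r)\log x}\exp\Big(\sum_{p\le x,\ p\nmid r}\frac{f(p)}p\Big).
\end{equation}

\noindent\textbf{Short Euler products} \cite[Prop.~2.2]{GS}. For all but $O(x^{1/3})$ discriminants $|e|\le x$,
\begin{equation}\label{short}
L(1,\chi_e)\asymp\prod_{p\le(\log x)^8}\Big(1-\frac{\chi_e(p)}p\Big)^{-1}.
\end{equation}

\subsection{Moments of $L$-Values}
For discriminants $e$ and $d$, put
$$\eta(e)=L(1,\chi_e)^{16}+L(1,\chi_e)^{-16},\qquad \bar\eta(d)=2^{-\omega(d)}\sum_{d_1}\eta(d_1),$$
where $d_1$ runs over the factors of $d$ other than $1$.

\begin{lemma}\label{moments}
We have $\sum_{|d|\le x}\big(\eta(d)+\bar\eta(d)\big)\ll x$.
\end{lemma}
\begin{proof}
We first show that for $t\in\{1/2,1\}$,
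\begin{equation}\label{wm}
\sum_{|e|\le x}t^{\omega(e)}\eta(e)\ll x(\log x)^{t-1}.
\end{equation}
The exceptions to \eqref{short} are negligible by Siegel's theorem. For the other $e$ we have $L(1,\chi_e)\asymp\exp(\sum_{p\le y}\chi_e(p)/p)$, where $y=\frac1{10}\log x$.

Put $r=4\prod_{p\le y}p$, so that $r\le x^{1/9}$ for large $x$. Write $e=\pm gn$ with $g\mid r$ and $(n,r)=1$. Fix the sign and $g$. By \eqref{Shiu}, the sum of $t^{\omega(n)}$ over one class modulo $r$ is
$$\ll \frac{x(\log x)^{t-1}}{g\varphi(r)(\log y)^t}.$$
As the class varies, the values $\chi_e(p)$ for odd $p\le y$ not dividing $g$ are independent uniform signs. The mean of $\exp(\pm16\sum_{p\le y}\chi_e(p)/p)$ is therefore $\ll\prod_p\cosh(16/p)\ll1$. Since $\sum_{g\mid r}t^{\omega(g)}/g\ll(\log y)^t$, we obtain \eqref{wm}.

The case $t=1$ is the bound for $\eta$. The case $t=1/2$ gives
$$\sum_{|d|\le x}\bar\eta(d)\ll x\sum_{n\le x/3}\frac{2^{-\omega(n)}}{n\sqrt{\log(x/n)}}\ll x,$$
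by dyadic summation and the bound $\sum_{n\le u}2^{-\omega(n)}\ll u/\sqrt{\log 2u}$.
\end{proof}

\subsection{Biased Characters}
\begin{definition}
Let $y\ge Y$. A discriminant $e$ with $|e|\le X^2$ is \emph{$y$-biased} if
$$\Big|\sum_{y<q\le2y}\chi_e(q)\Big|>\frac y{\log^2y},$$
where $q$ runs over primes.
\end{definition}

\begin{lemma}\label{biased}
The sum of $|e|^{-2/5}$ over the $y$-biased $e$ is $O((\log y)^{-3})$.
\end{lemma}
\begin{proof}
Let $3\le t\le X^2$ and $u=\lceil2\log t/\log y\rceil$. The $u$-th power of the sum over $q$ has length at most $(2y)^u$. Its coefficients are at most $u!$, and their total is at most $y^u$. The multiplicative large sieve gives
$$\sum_{|e|\le t}\Big|\sum_{y<q\le2y}\chi_e(q)\Big|^{2u}\le\big(t^2+(2y)^u\big)u!\,y^u\le2(2u)^uy^{2u}.$$
So there are at most $2(2u\log^4y)^u$ biased $e$ with $|e|\le t$.

If $t>y$, this is at most $2y^{u/10}\le2t^{3/10}$, because $u\le\LL\le y^{1/20}$. If $t\le y$, it is $O(\log^8y)$. By Siegel--Walfisz, no biased $e$ has $|e|\le\log^{30}y$. The count is therefore $O(t^{3/10})$ in all cases, and partial summation finishes the proof.
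\end{proof}

\begin{lemma}\label{fullcup}
We have $c(d)=\omega(d)$ for all but $o(X)$ discriminants $|d|\le X$.
\end{lemma}
\begin{proof}
Call a prime $p\le X$ bad if $p>X\exp(-\LL^{1/2})$, or if the discriminant of one of $\QQ(\sqrt{\pm p})$ is $2^jY$-biased for some $j\ge0$. By Mertens' theorem and Lemma~\ref{biased}, the reciprocals of the bad primes have sum $o(1)$. We discard the $d$ that have a bad prime divisor.

For any other $p$, let $\mathcal S_p$ be the set of primes $\ell\le\exp(\LL^{1/2})$ with $\ell\equiv3\pmod4$ and $(\frac p\ell)=-1$. Then $p$ is inert in $\QQ(\sqrt{-\ell})$ for $\ell\in\mathcal S_p$. The set $\mathcal S_p$ contains a proportion $\frac14+o(1)$ of the primes of each interval $(2^jY,2^{j+1}Y]$ in its range. Hence $\sum_{\ell\in\mathcal S_p}1/\ell\gg\log\LL$.

Apply \eqref{Shiu} with $r=1$ to $f(n)=2^{-\#\{\ell\in\mathcal S_p:\,\ell\mid n\}}$. It shows that $O(X\LL^{-c}/p)$ multiples of $p$ up to $X$ have fewer than two prime divisors in $\mathcal S_p$, for some absolute $c>0$. The sum over $p$ is $o(X)$. Now apply Lemma~\ref{cup}(2).
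\end{proof}

\section{Separating the Small Primes}\label{S4}

\begin{definition}
Let $S(d)$ be the set of primes $p\mid d$ with $Y_1<p\le X^{1/\log\LL}$. A prime of a number field is \emph{small} if it lies over a rational prime at most $Y_1$. It is \emph{large} if it is not small and does not lie over $S(d)$.
\end{definition}

Let $F$ be a real multiquadratic field and $\Sigma$ a finite set of odd primes. We write $V_F(\Sigma)$ for the group of even characters of $F$ unramified outside $\Sigma$. It is the group of $\pm1$-valued characters of the ray class group modulo $\prod_{p\in\Sigma}p$, with no condition at infinity.

If $W$ is a group of characters unramified at $\q$, the \emph{class} $[\q]$ is the element $\psi\mapsto\psi(\q)$ of the dual group $\widehat W$.

\begin{definition}
The discriminant $d$ is \emph{separating} for $F$ if $V=V_F(S(d))$ satisfies the following conditions.
\begin{itemize}
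\item[(S1)] $|V|\ge Y^5$.
\item[(S2)] The product of the classes of one, two, three or four distinct small primes of $F$ is never trivial.
\item[(S3)] For every $v\in\widehat V$, the sum of $\N\q^{-s_0}$ over the large primes $\q$ of class $v$ is at most $Y^{-4}$.
\end{itemize}
\end{definition}

\begin{proposition}\label{sep}
There is an absolute constant $B=2^k$ with the following property. For each fixed real multiquadratic field $F$ of degree $B$, all but $o(X)$ discriminants $|d|\le X$ are separating for $F$.
\end{proposition}

Implied constants in this section may depend on $F$. Let $P$ be the set of primes in $(\exp\LL^{2/3},\exp\LL^{5/6}]$, and put $\lambda=\sum_{p\in P}1/p\sim\frac16\log\LL$.

\begin{lemma}\label{collision}
Suppose that $B$ is sufficiently large. Let $\mathfrak n$ be a product of between one and four distinct primes of $F$, all over rational primes at most $Y_2$. Then there are only $O(XY^{-41})$ discriminants $|d|\le X$ such that $|S(d)\cap P|\ge\lambda/2$ and $\psi(\mathfrak n)=1$ for all $\psi\in V_F(S(d)\cap P)$.
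\end{lemma}
\begin{proof}
For such a $d$, the ideal $\mathfrak n$ is a square in the ray class group. Thus $\mathfrak n\mathfrak a^2=(\alpha)$ for some $\mathfrak a$ and some $\alpha$ that is a local square at every prime above $S(d)\cap P$. Given $\mathfrak n$, there are at most $2^Bh(F)$ possibilities for $\alpha$ modulo squares. Fix one.

Let $\widetilde F$ be the Galois closure of $F(\sqrt\alpha)$ over $\QQ$. Its degree is bounded, it is unramified at $P$, and $\log\Delta_{\widetilde F}\ll\LL^{1/4}$. If $p\in S(d)\cap P$, the primes of $F$ above $p$ split completely in $\widetilde F$. So the Frobenius of $p$ lies in
$$C=\{g\in\Gal(\widetilde F/\QQ):g^2=1\}.$$
We claim that $C$ has density at most $\delta=32/B+2^{-B/64}$.

Put $\Gamma=\Gal(F/\QQ)$. Its decomposition groups have order at most $8$, so at most $32$ elements of $\Gamma$ fix $\mathfrak n$. Let $\gamma$ be any other element. The module $A=\Gal(\widetilde F/F)$ is dual to the span $R$ of the conjugates of $\alpha$ in $F^\times/F^{\times2}$. The lifts of $\gamma$ that lie in $C$, if there are any, form a coset of the kernel of $1+\gamma$ on $A$. Their proportion among all lifts is thus at most $1/|(1+\gamma)R|$.

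The space $(1+\gamma)R$ is spanned by the conjugates of $\alpha\gamma(\alpha)$. Each conjugate has odd valuation at between one and eight primes, and together they involve at least $B/8$ primes. A basis chosen among them involves all these primes, so it has at least $B/64$ elements. This proves the claim.

By \eqref{Cheb} and partial summation, the primes of $P$ with Frobenius in $C$ have reciprocal sum at most $3\delta\lambda$. Our $d$ is divisible by $u=\lceil\lambda/2\rceil$ of them. The number of such $d$ is at most
$$2X\frac{(3\delta\lambda)^u}{u!}\le2X(6e\delta)^{\lambda/2}.$$
This is $O(X\LL^{-820})=O(XY^{-41})$ once $B$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sep}]
By the Tur\'an--Kubilius inequality, we may assume that $|S(d)\cap P|\ge\lambda/2$. We may also assume that $S(d)$ contains a set $\Sigma$ of $\lceil\frac1{20}\log\LL\rceil$ primes below $\exp(\LL^{1/10})$.

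Each prime of $\Sigma$ has at least $B/2$ primes of $F$ above it, and the units modulo squares have rank $B$. Therefore
$$|V_F(\Sigma)|\ge2^{B|\Sigma|/2-B}\ge Y^5$$
if $B$ is large enough. This gives (S1).

There are $O(Y^{40})$ products of at most four small primes. By Lemma~\ref{collision}, (S2) fails for only $O(X/Y)$ of the remaining $d$.

For (S3), first let $\mu_d(v)$ be the sum of $1/\N\q$ over the large primes of class $v$ with $\N\q\le Y_2$. Expand the square and apply Lemma~\ref{collision} to each pair of distinct primes. Summing over the remaining $d$, we get
$$\sum_d\sum_v\mu_d(v)^2\ll X\big(Y_1^{-1}+(\log\LL)^2Y^{-41}\big)\ll XY^{-10}.$$
Apart from $O(XY^{-2})$ values of $d$, we thus have $\mu_d(v)\le\frac12Y^{-4}$ for all $v$.

For the primes with $\N\q>Y_2$, we use only the characters in $V_F(\Sigma)$, which are unramified at these primes. A field cut out by two such characters has logarithmic discriminant $o(\LL^{1/9})$, so its zeta function has at most one zero in $(1-\LL^{-1/9},1)$. It follows that at most one nontrivial $\psi\in V_F(\Sigma)$ has a zero of $L_F(s,\psi)$ in this interval. The fixed function $\zeta_F$ has none.

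For every other nontrivial $\psi$, applying \eqref{Cheb} to $F_\psi/F$ gives
$$\sum_{\N\q\le x}\psi(\q)\ll xe^{-c\sqrt{\log x}}\qquad(x\ge Y_2).$$
Hence $\sum_{\N\q>Y_2}\psi(\q)\N\q^{-s_0}\ll\exp(-c'\LL^{1/8})$. For the trivial character and the possible exception, this sum is $O(\log\zeta_F(s_0))=O(\LL^2)$. By orthogonality, the primes with $\N\q>Y_2$ in any one class contribute
$$\ll\LL^2Y^{-5}+\exp(-c'\LL^{1/8})=o(Y^{-4}).$$
This proves (S3).
\end{proof}

\section{Typical Discriminants}\label{S5}

\subsection{The Conditions}
Fix $B=2^k$ as in Proposition~\ref{sep}, and fix large integers $z$ and $T$. Until the end of Section~\ref{S7}, implied constants may depend on $z$ and $T$, and $X$ is large in terms of both. Consider the following conditions on a discriminant with $|d|\le X$.
\begin{itemize}
\item[(T1)] We have $|d|>X^{1/2}$ and $\omega(d)\le2\log\LL$. At most $\sqrt{\log\LL}$ prime divisors of $d$ lie outside $S(d)$. The prime divisors up to $X^{1/\log\LL}$ have product at most $X^{1/100}$.
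\item[(T2)] At least $k+2$ primes $p\le z$ with $p\equiv3\pmod4$ divide $d$.
\item[(T3)] For every factorization $d=d_1d_2$ with $d_2\ne1$, we have $\eta(d_i)\le T\log^4(3|d_1|)$ whenever $d_i\ne1$.
\item[(T4)] For every $Y$-biased $e$, we have $\gcd(d,e)<\sqrt{|e|}$.
\end{itemize}
Condition (T1) implies that $d$ has a prime divisor greater than $X^{1/\log\LL}$.

\begin{lemma}\label{signs}
Let $d,d'$ satisfy \textup{(T1)--(T3)}, and let $\sigma\colon\PP_d\to\PP_{d'}$ be an isomorphism. Then $d$ and $d'$ have the same sign.

Moreover, there is a constant $z'=z'(z,T)\ge z!$ with the following property. Suppose that $d<0$ and that $d_1$ is a factor of $d$ with $1<d_1\le z!$. Then $K_d(\sqrt{d_1})^\sigma=K_{d'}(\sqrt{d_1'})$ for a factor $d'_1$ of $d'$ with $1<d_1'\le z'$.
\end{lemma}
\begin{proof}
By Lemma~\ref{transport} and \eqref{Kur}, $\sigma$ preserves the quantity
$$\nu(d,d_1)=\frac{h^+(K_d(\sqrt{d_1}))}{h^+(K_d)^2}\asymp\frac{R_d}{R_{d_1}R_{d_2}}\cdot\frac{L(1,\chi_{d_1})L(1,\chi_{d_2})}{L(1,\chi_d)}.$$
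If $d<0$, every unramified quadratic extension arises from a factor $d_1>1$, and (T3) gives $\nu(d,d_1)\ll(\log d_1)^{-1/2}\ll1$. If $d>0$, take $d_1=-p$ with $p$ as in (T2). Then $\nu(d,d_1)\gg R_d\gg\LL$. So the signs agree.

If $d<0$ and $1<d_1\le z!$, then (T3) gives $\nu(d,d_1)\gg1$. Hence $1\ll\nu(d',d_1')\ll(\log d_1')^{-1/2}$, which bounds $d_1'$.
\end{proof}

\begin{definition}
Let $\mathcal F$ be the finite set of real multiquadratic fields of degree $B$ whose quadratic subfields all have discriminant at most $z'$. A discriminant $|d|\le X$ is \emph{typical} if it satisfies (T1)--(T4) and is separating for every $F\in\mathcal F$.
\end{definition}

\begin{lemma}\label{typical}
For every $\varepsilon>0$ there are $z$ and $T$ such that, for large $X$, at most $\varepsilon X$ discriminants $|d|\le X$ are not typical.
\end{lemma}
\begin{proof}
On average over $|d|\le X$, the number of prime divisors outside $S(d)$ is $O(\log\log\LL)$. The logarithm of the product in (T1) has average $O(\LL/\log\LL)$. With the Tur\'an--Kubilius inequality, this shows that (T1) fails $o(X)$ times. The same inequality shows that (T2) fails at most $\varepsilon X/3$ times if $z$ is large.

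By Lemma~\ref{moments}, the number of failures of (T3) is at most an absolute constant times
$$\frac XT\Big(1+\sum_{d_1\ne1}\frac{1+\eta(d_1)}{|d_1|\log^4(3|d_1|)}\Big).$$
The series converges by the same lemma, so this number is at most $\varepsilon X/3$ if $T$ is large.

A given $e$ causes at most $2X\tau(|e|)/\sqrt{|e|}\ll X|e|^{-2/5}$ failures of (T4), where $\tau$ is the divisor function. By Lemma~\ref{biased}, the total is $o(X)$. Finally, apply Proposition~\ref{sep} to each $F\in\mathcal F$.
\end{proof}

Call a prime $q\in(Y,2Y]$ a \emph{test prime}.

\begin{lemma}\label{identify}
Let $d,d'$ be typical, with $\omega(d)=\omega(d')$. Let $E$ be a subfield of the genus field of $K_d$, of degree at most $2B^2$. Suppose that all but $O(Y^{9/10})$ of the test primes that split completely in $E$ also split in $K_{d'}$. Then $d=d'$.
\end{lemma}
\begin{proof}
The discriminant $e$ of any quadratic subfield of $EK_{d'}$ divides $\operatorname{lcm}(d,d')$. So $|e|\le\gcd(d,e)\gcd(d',e)$, and by (T4), $e$ is not $Y$-biased.

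If $K_{d'}\not\subset E$, orthogonality now gives $\gg Y/\log Y$ test primes that split completely in $E$ and are inert in $K_{d'}$. This contradicts the hypothesis. Hence $K_{d'}\subset E$, and $d'$ is a factor of $d$. Since $\omega(d)=\omega(d')$, the two are equal.
\end{proof}

\subsection{Reading Primes from $L$-Values}
Let $d$ be typical, and suppose that we are given:
\begin{itemize}
\item real subfields $F\subseteq E$ of the genus field of $K_d$, with $F\in\mathcal F$ and $[E:\QQ]\le2B^2$;
\item a subgroup $V_0\le V_F(S(d))$ of index at most $\LL$;
\item a group $W$ of even characters of $E$, unramified outside $S(d)$, that contains the restrictions of the characters in $V_0$;
\item the restriction $\chi$ to $E$ of $\chi_e$, for a negative factor $e$ of $d$.
\end{itemize}
We set $\chi(\Q)=0$ at primes where $\chi$ ramifies. By (S1), $|W|\gg Y^4$. For $v\in\widehat W$, define
$$\Phi(v)=\frac1{|W|}\sum_{\psi\in W}v(\psi)\log L_E(1,\chi\psi).$$
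A small prime of $F$ is \emph{isolated} if its class in $\widehat{V_0}$ is nontrivial and differs from the class of every other small prime of $F$.

If a prime $\Q$ of $E$ has residue degree $f\in\{1,2\}$ over a small or large prime $\q$ of $F$, then
\begin{equation}\label{norm}
[\Q]\in\widehat W\quad\text{pulls back to}\quad[\q]^f\in\widehat{V_0}.
\end{equation}

\begin{proposition}\label{read}
At most $2\LL$ small primes of $F$ are not isolated. For every $v\ne1$,
\begin{equation}\label{Phi}
\Phi(v)=\sum_{\Q\ \mathrm{small},\ [\Q]=v}\chi(\Q)\ath\frac1{\N\Q}+O(Y^{-3}).
\end{equation}
\end{proposition}
\begin{proof}
Consider the at most $\LL$ classes on $V_F(S(d))$ that are trivial on $V_0$. By (S2), each can be written as a product of the classes of one or two distinct small primes in at most one way. Every prime that is not isolated occurs in such a product. This proves the first assertion.

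Each $\xi=\chi\psi$ is odd and satisfies $\Delta_{E_\xi}\le X^{O(1)}$. By \eqref{CM}, $L_E(1,\xi)\ge X^{-O(1)}$. The convexity bound and Cauchy's formula give $|L'_E(s,\xi)|\le X^{O(1)}$ for $1\le s\le s_0$. Hence
$$\log L_E(1,\xi)=\log L_E(s_0,\xi)+O(1/X),$$
and at $s_0$ the Euler product converges absolutely.

The primes over $S(d)$ contribute $O(\LL/Y_1)$. At any other prime, the logarithm of the Euler factor is
$$\chi(\Q)\psi(\Q)\ath(\N\Q^{-s_0})-\tfrac12\chi(\Q)^2\log(1-\N\Q^{-2s_0}).$$
The second term does not depend on $\psi$, so it does not contribute to $\Phi(v)$. The first term contributes only if $[\Q]=v$.

Large primes of residue degree $2$ over $F$ contribute $O(1/Y_1)$. By \eqref{norm}, the other large primes of class $v$ lie over primes of $F$ in at most $\LL$ classes on $V_F(S(d))$. By (S3), they contribute $O(\LL Y^{-4})$. For the small primes, replacing $s_0$ by $1$ costs $O(1/X)$.
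\end{proof}

The precision in \eqref{Phi} is enough to recover a test prime exactly.

\begin{lemma}\label{exact}
Let $q$ be a test prime, let $n\ge2$ be an integer, and let $j\ne0$ and $j'$ be bounded integers. If $j/q=j'\ath(1/n)+O(Y^{-3})$, then $j'n^{-1}=jq^{-1}$ and $q\mid n$. If $n$ is a prime power, then $n=q$ and $j'=j$.
\end{lemma}
\begin{proof}
We must have $j'\ne0$ and $n\asymp Y$, so $\ath(1/n)=1/n+O(Y^{-3})$. The integer $jn-j'q$ is then $O(1/Y)$, and hence zero. As $q>|j|$, we get $q\mid n$. The last assertion follows from $n<q^2$.
\end{proof}

\section{Real Quadratic Fields}\label{S6}

\begin{proposition}\label{real}
If $d,d'>0$ are typical and $\PP_d\simeq\PP_{d'}$, then $d=d'$.
\end{proposition}

Fix an isomorphism $\sigma$. We do not know that it respects complex conjugation, so we work with characters that have the required parity on both sides.

\subsection{Interpretation of the Class Numbers}
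Every element of $\XX(K_d)$ is even or odd. Let $U$ be the subgroup of even characters $\psi$ for which $\psi^\sigma$ is also even. It has index at most $4$.

The $k+2$ primes in (T2) give independent elements of $\XX(K_d)$, and their span meets $U$ in rank at least $k$. So the genus field contains some $F\in\mathcal F$ whose characters restrict into $U$. In the same way, we find $F'\in\mathcal F$ for $d'$ and $\sigma^{-1}$. Let $E$ be the compositum of $FK_d$ and $(F'K_{d'})^{\sigma^{-1}}$, and put $E'=E^\sigma$. Both fields are real and multiquadratic of degree at most $2B^2$, with $F\subset E$ and $F'\subset E'$.

Let $W$ be the group of even $\psi\in\XX(E)$ for which $\psi^\sigma$ is even. It has bounded index in $\XX(E)$. The primes of $S(d)$ are odd, unramified in $F$ and ramified in $K_d$. Hence the characters in $V_F(S(d))$ become unramified over $FK_d$, and those whose restrictions to $E$ lie in $W$ form a subgroup $V_0$ of bounded index. Define $V_0'$ in the same way for $W'=W^\sigma$.

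By (T2), the conditions ``$\chi$ is even'' and ``$\chi^\sigma$ is even'' define proper subgroups of $\XX(K_d)$. A group is not the union of two proper subgroups, so there is a $\chi$ with both $\chi$ and $\chi^\sigma$ odd. We are now in the setting of Proposition~\ref{read} on both sides. Let $\Phi$ and $\Phi'$ be the two transforms, and identify $\widehat W$ with $\widehat{W'}$.

\begin{lemma}\label{realPhi}
For $v\ne1$, we have $\Phi(v)=\Phi'(v)+O(Y^{-3})$.
\end{lemma}
\begin{proof}
For $\psi\in W$, the fields $E_{\chi\psi}$ and $E'_{\chi^\sigma\psi^\sigma}$ are unramified CM extensions of $E$ and $E'$. They have the same class number, by Lemma~\ref{transport}. By \eqref{CM}, the difference
$$\log L_E(1,\chi\psi)-\log L_{E'}(1,\chi^\sigma\psi^\sigma)$$
is independent of $\psi$, except for a bounded error at boundedly many $\psi$. Its transform at $v\ne1$ is therefore $O(1/|W|)$.
\end{proof}

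\subsection{Proof of Proposition~\ref{real}}
\begin{proof}
Consider the test primes $q\nmid dd'$ that split completely in $E$. Discard the $O(\LL)$ that lie under a non-isolated prime of $F$. For each remaining $q$, choose $\Q\mid q$ in $E$ and put $v_q=[\Q]$.

By \eqref{norm}, the classes $v_q$ are distinct and nontrivial, and all small primes of class $v_q$ lie over one prime of $F$. These primes all have norm $q$. The character $\chi$ comes from $\QQ$, so it takes the same value $\pm1$ on each of them. By \eqref{Phi} and Lemma~\ref{realPhi},
\begin{equation}\label{jq}
\Phi'(v_q)=j/q+O(Y^{-3})
\end{equation}
for a bounded integer $j\ne0$.

Now look at the small primes of $E'$ of class $v_q$. We discard $q$ in each of the following cases.
\begin{enumerate}
\item One of them lies over a non-isolated prime of $F'$. This occurs for $O(\LL)$ values of $q$.
\item One of them lies over a rational prime at most $Y^{1/2}$. This occurs for $O(Y^{1/2})$ values of $q$.
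\item Neither case above occurs, but those of residue degree $2$ over $F'$ contribute more than $1/(10Y)$ in absolute value to \eqref{Phi}. The total over all classes of these contributions is $\ll\sum_{n>Y^{1/2}}n^{-2}\ll Y^{-1/2}$. So this too occurs for $O(Y^{1/2})$ values of $q$.
\end{enumerate}
For any other $q$, \eqref{jq} shows that the class $v_q$ contains a small prime $\Q'$ of residue degree one over an isolated prime $\q'$ of $F'$. By \eqref{norm}, every small prime of this class then has residue degree one over $\q'$. Thus
$$\Phi'(v_q)=j'\ath(1/\N\Q')+O(Y^{-3})$$
for a bounded integer $j'$. Lemma~\ref{exact} gives $\N\Q'=q$. Since $K_{d'}\subset E'$ and $q\nmid d'$, the prime $q$ splits in $K_{d'}$. Lemma~\ref{identify} now gives $d=d'$.
\end{proof}

\section{Imaginary Quadratic Fields}\label{S7}

\begin{proposition}\label{imag}
There are only $O(X^{5/8})$ typical $d<0$ for which some typical $d'<0$ with $d'\ne d$ has $\PP_{d'}\simeq\PP_d$.
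\end{proposition}

\subsection{Interpretation of the Class Numbers}
Let $d,d'<0$ be typical, and let $\sigma\colon\PP_d\to\PP_{d'}$ be an isomorphism. By (T2), the genus field of $K_d$ contains a real field $F$ of degree $B$ whose quadratic subfields have discriminant at most $z!$. Put $M=FK_d$, and let $F'$ be the maximal real subfield of $M^\sigma$. Then $M^\sigma=F'K_{d'}$, and Lemma~\ref{signs} shows that $F,F'\in\mathcal F$.

\begin{lemma}\label{descent}
Restriction embeds $V_F(S(d))$ in $\XX(M)$ with index at most $\LL$. The same holds for $V_{F'}(S(d'))$ in $\XX(M^\sigma)$.
\end{lemma}
\begin{proof}
The restrictions are unramified, as in Section~\ref{S6}. Restriction is injective on even characters because $\chi_d$ is odd.

The characters in $\XX(M)$ that are trivial on ideals extended from $F$ form a subgroup of index at most $h(F)$. Such a character satisfies $\psi(\mathfrak a\bar{\mathfrak a})=1$, so it is invariant under $\Gal(M/F)$. A complex conjugation splits the map from the absolute Galois group of $F$ to $\Gal(M/F)$. Hence $\psi$ extends to a character of $F$, which is necessarily unramified outside $d$.

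For such a character of $F$ to lie in $V_F(S(d))$, it must satisfy $O(1)$ linear conditions at infinity and $O(1)$ at each prime divisor of $d$ outside $S(d)$. By (T1), the total index is at most $\exp(O(\sqrt{\log\LL}))\le\LL$. The argument for $F'$ is identical.
\end{proof}

Regard the two groups in the lemma as subgroups of $\XX(M)$ and $\XX(M^\sigma)$, and put
$$W=V_F(S(d))\cap V_{F'}(S(d'))^{\sigma^{-1}},\qquad W'=W^\sigma.$$
These have index at most $\LL$ in $V_F(S(d))$ and $V_{F'}(S(d'))$ respectively. We apply Proposition~\ref{read} with $E=F$, $V_0=W$ and $\chi=\chi_d$, and likewise for $d'$. Again we call the transforms $\Phi$ and $\Phi'$, and identify $\widehat W$ with $\widehat{W'}$.

\begin{definition}
The \emph{datum} of $(d,d',\sigma)$ consists of $F$, $F'$, $S(d)$, $S(d')$, the groups $W$ and $W'$ of characters of $F$ and $F'$, and the isomorphism $\psi\mapsto\psi'$ between them induced by $\sigma$.
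\end{definition}

By (T1), there are at most $X^{1/100}$ choices for each of $S(d)$ and $S(d')$. The graph of the isomorphism is a subspace of an $\FF_2$-space of dimension $O(\log\LL)$, so it has $\exp(O(\log^2\LL))$ possibilities. There are therefore at most $X^{1/40}$ data.

\begin{lemma}\label{junk}
There is a function $J$ on $\widehat W$, depending only on the datum, such that
$$\Phi(v)-\Phi'(v)=J(v)+O(Y^{-3})\qquad(v\ne1).$$
\end{lemma}
\begin{proof}
Let $1\ne\psi\in W$. The field $M_\psi=F_\psi K_d$ is a CM extension of $F_\psi$. It is unramified of degree $2B$ over $K_d$, so $\Delta_{M_\psi}=|d|^{2B}$. The extension $M_\psi/F_\psi$ ramifies at any prime divisor of $d$ greater than $X^{1/\log\LL}$, so $Qw=2$. Formula \eqref{CM} becomes
$$h(M_\psi)=\frac{2|d|^BL_F(1,\chi_d)}{(2\pi)^{2B}}\cdot\frac{h(F_\psi)}{\sqrt{\Delta_{F_\psi}}}\cdot L_F(1,\chi_d\psi).$$
The first factor does not depend on $\psi$, and the second depends only on $F$ and $\psi$.

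By Lemma~\ref{transport}, the left side equals its counterpart for $d'$. So for $\psi\ne1$, the difference $\log L_F(1,\chi_d\psi)-\log L_{F'}(1,\chi_{d'}\psi')$ is a constant of size $O(\LL)$ plus a function of $\psi$ determined by the datum. Extend this function by zero at $\psi=1$, and let $J$ be its transform. The discrepancy at $\psi=1$ contributes $O(\LL/|W|)=O(Y^{-3})$.
\end{proof}

\subsection{Proof of Proposition~\ref{imag}}
\begin{proof}
Fix a datum, and let $\mathcal P$ be the set of pairs $(d,d')$ that give rise to it. For each test prime $q$ that splits completely in $F$, choose $\q\mid q$ and put $v_q=[\q]$. Discard $q$ if $\q$ is not isolated, or if $v_q$ is the class of a non-isolated small prime of $F'$. By Proposition~\ref{read}, this removes $O(\LL)$ primes. The remaining set $\mathcal Q$ depends only on the datum.

For $q\in\mathcal Q$, there is at most one small prime $\q'$ of $F'$ of class $v_q$, and it too depends only on the datum. By \eqref{Phi} and Lemma~\ref{junk}, every $(d,d')\in\mathcal P$ satisfies
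\begin{equation}\label{key}
\frac{\chi_d(q)}q-\chi_{d'}(\q')\ath\frac1{\N\q'}=J(v_q)+O(Y^{-3}).
\end{equation}
The second term is omitted if $\q'$ does not exist.

Call $q\in\mathcal Q$ \emph{free} if $\chi_d(q)$ takes both values $1$ and $-1$ as $(d,d')$ runs over $\mathcal P$. For free $q$, subtract two instances of \eqref{key} with these two values. The unknown term $J(v_q)$ cancels, so $\q'$ exists and
$$2/q=j'\ath(1/\N\q')+O(Y^{-3}),$$
where $j'$ is the difference of the two values of $\chi_{d'}(\q')$. By Lemma~\ref{exact}, $\N\q'=q$ and $j'=2$. In the first instance we therefore have $\chi_d(q)=\chi_{d'}(\q')=1$, and so $J(v_q)=O(Y^{-3})$. Returning to \eqref{key}, we conclude that
$$\chi_d(q)=\chi_{d'}(q)\qquad\text{for every free $q$ and every }(d,d')\in\mathcal P.$$

Suppose that at most $Y^{9/10}$ primes of $\mathcal Q$ are not free. Then Lemma~\ref{identify}, with $E=FK_d$, shows that $d=d'$ for every pair in $\mathcal P$.

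Otherwise there are more than $Y^{9/10}$ test primes $q$ modulo each of which the first coordinates $d$ avoid $(q-1)/2$ residue classes. By the arithmetic large sieve, the number of these $d$ is $O(X/H)$, where
$$H=\sum_r\prod_{q\mid r}\frac{q-1}{q+1}$$
and $r\le\sqrt X$ runs over squarefree products of these primes. Keep only the products of $u=\lfloor\log\sqrt X/\log2Y\rfloor$ primes. Since $2u\le\LL=Y^{1/20}$,
$$H\ge\Big(\frac{Y^{9/10}}{2u}\Big)^u\ge Y^{17u/20}=X^{17/40-o(1)}\ge X^{2/5}.$$
Each datum thus accounts for $O(X^{3/5})$ values of $d$ having a partner $d'\ne d$. Summing over the at most $X^{1/40}$ data gives $O(X^{5/8})$.
\end{proof}

\section{Proof of the Main Theorems}\label{S8}

Order the discriminants by absolute value, breaking ties arbitrarily. Let $\mathcal D$ be the set of those $d$ that come first in the isomorphism class of $\PP_d$.

\begin{proposition}\label{dense}
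Only $o(X)$ discriminants $|d|\le X$ lie outside $\mathcal D$.
\end{proposition}
\begin{proof}
Let $\varepsilon>0$, and choose $z$ and $T$ as in Lemma~\ref{typical}. Remove the discriminants that are not typical and the exceptions in Proposition~\ref{imag}. For large $X$, this removes at most $2\varepsilon X$ of them. By Lemma~\ref{signs} and Propositions~\ref{real} and~\ref{imag}, the rest have pairwise non-isomorphic groups. The number of $d\in\mathcal D$ with $|d|\le X$ equals the number of isomorphism classes that occur for $|d|\le X$, so the claim follows.
\end{proof}

It remains to exclude partners $d'$ that are atypical or much larger than $d$.

\begin{proof}[Proof of Theorem~\ref{A}]
Let $T_0\ge1$. Consider the $d\in\mathcal D$ with
$$|d|\le X,\qquad c(d)=\omega(d),\qquad \eta(d)+\bar\eta(d)\le T_0.$$
By Proposition~\ref{dense} and Lemmas~\ref{fullcup} and~\ref{moments}, this omits $O(X/T_0)+o(X)$ discriminants, with an absolute implied constant. It suffices to show that, for fixed $T_0$, only $o(X)$ of these $d$ have a partner $d'\ne d$ with $\PP_{d'}\simeq\PP_d$. From now on, constants may depend on $T_0$.

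Choose a partner for each $d$ that has one. Distinct $d\in\mathcal D$ have distinct partners, and no partner lies in $\mathcal D$. Since $c(d')=c(d)=\omega(d)=\omega(d')$, Lemma~\ref{cup}(1) shows that $d'$ has a negative prime discriminant.

At most one eighth of the factors of $d$ have $\eta(d_1)>8T_0$. By \eqref{Kur}, we therefore have $h^+(K_d)\ll\sqrt X$, and
$$h^+((K_d)_\chi)/h^+(K_d)\ll\sqrt X$$
for all but at most a quarter of the $\chi\in\XX(K_d)$. By Lemma~\ref{transport}, the same holds for $K_{d'}$.

Suppose that $|d'|>X$. If $d'<0$, then \eqref{Kur} gives $L(1,\chi_{d'})\ll\sqrt{X/|d'|}$. If $d'>0$, then half the characters in $\XX(K_{d'})$ are odd. At least a quarter of all the characters therefore come from factorizations with $d_1',d_2'<0$ and
$$L(1,\chi_{d_1'})L(1,\chi_{d_2'})\ll\sqrt{X/d'}.$$
In each such factorization, one of the two values is $\ll(X/d')^{1/4}$. For either sign of $d'$, we conclude that
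$$\eta(d')+\bar\eta(d')\gg(|d'|/X)^4.$$
By Lemma~\ref{moments}, for any $U\ge1$ the number of partners with $|d'|>UX$ is
$$\ll\sum_{|d'|>UX}\Big(\frac X{|d'|}\Big)^4\big(\eta(d')+\bar\eta(d')\big)\ll\frac X{U^3}.$$
For fixed $U$, Proposition~\ref{dense} shows that there are $o(X)$ partners with $|d'|\le UX$. Let $X\to\infty$, and then $U\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The map $n\mapsto d(n)$ is injective, and $|d(n)|\le4n$. So $d(n)$ has the property in Theorem~\ref{A} for all but $o(X)$ squarefree $n\le X$. If $m$ has the same coloring numbers as such an $n$, then $\Pi_{d(m)}\simeq\Pi_{d(n)}$ by Proposition~\ref{coltopi}. Hence $d(m)=d(n)$, and $m=n$.
\end{proof}

\end{document}
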